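\documentclass[10pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,margin=2.8cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\mcS}{\mathcal{S}}
\newcommand{\scrE}{\mathscr{E}}
\newcommand{\scrP}{\mathscr{P}}
\newcommand{\scrO}{\mathscr{O}}
\newcommand{\scrD}{\mathscr{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Div}{div}

\begin{document}

\begin{center}
{\LARGE\sffamily The least number of solutions of superlinear\\[0.15cm] singular stochastic elliptic PDEs}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

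\vspace{0.6cm}

\begin{center}
\begin{minipage}{0.85\textwidth}
\footnotesize \textbf{\textsf{Abstract.}} Let $H=\Delta+\xi$ be the Anderson operator on a closed surface and let $a\in L^p$, with $p>1$. Bailleul, Eulry \& Robert proved that the equation
$$
-Hu+au=f(\cdot,u)
$$
has a non-zero solution when $f$ is superlinear in the sense of Ambrosetti \& Rabinowitz, and infinitely many when $f$ is also odd. We find the exact number of solutions that can be guaranteed without parity. If $-H+a$ is positive definite there are always three non-zero solutions, and for some $f$ there are exactly three. Otherwise there is an $f$ with exactly one. We also give a deterministic $f$ for which the equation has almost surely finitely many solutions. The construction applies to the Dirichlet Laplacian on a disc. There it shows that Wang's three solutions theorem is optimal, and that superlinear problems without symmetry need not have infinitely many solutions.

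\medskip

\textbf{\textsf{R\'esum\'e.}} Nous d\'eterminons le nombre minimal de solutions non nulles d'une \'equation elliptique surlin\'eaire associ\'ee \`a l'op\'erateur d'Anderson, sans hypoth\`ese de parit\'e. Il vaut trois si la partie lin\'eaire est d\'efinie positive, et un sinon. Il vaut aussi trois pour le probl\`eme de Dirichlet dans un disque.
\end{minipage}
\end{center}

\vspace{0.4cm}

\section{Introduction}

Fix a closed connected Riemannian surface $\mcS$ and a white noise $\xi$ on it. The H\"older regularity of $\xi$ is just below $-1$, so the Anderson operator $H=\Delta+\xi$ exists only after a renormalization. It was constructed on the torus by Allez \& Chouk \cite{AC}, and on closed surfaces by Mouzard \cite{Mou} and by Bailleul, Dang \& Mouzard \cite{BDM}. It is self-adjoint, with compact resolvent. This work is about the number of weak solutions of the equation
\begin{equation}\label{Eq}
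-Hu+au=f(\cdot,u),
\end{equation}
where $a\in L^p(\mcS)$ with $p>1$, and $f$ is superlinear with polynomial growth. The precise conditions on $f$ form Assumption \textbf{(A)} of Section \ref{SecThree}.

Under that assumption Bailleul, Eulry \& Robert proved that \eqref{Eq} has a non-zero solution \cite[Theorem 12]{BER}, and a sequence of solutions of unbounded energy if $f$ is odd \cite[Theorem 13]{BER}. Solutions obtained by constrained minimization appear in the work of Duan \& Zhang discussed in \cite{BER}, and in Mackowiak's work \cite{Mac} on a confined model. For the Dirichlet Laplacian on a bounded domain, Ambrosetti \& Rabinowitz \cite{AR} found two solutions, and infinitely many for odd $f$. Wang \cite{Wang} found a third one without parity; see also \cite{BW,LS,BLW}. Parity can be dropped in dimension one, by Nehari's method \cite{Neh}, and for some lower order perturbations of odd nonlinearities, as in the work of Bahri \& Lions \cite{BL}. Whether it can be dropped in general is a long-standing question, associated with Rabinowitz and Struwe. Its history is told in the recent preprint \cite{LL} of Li \& Li, which announces a positive answer.

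\smallskip

We show that the answer is negative, and we find the optimal form of the existence theorem of \cite{BER}. Write $\mu_0$ for the lowest eigenvalue of $-H+a$. Almost surely, for every $a$,
\begin{equation}\label{EqMain}
\min_{f\text{ satisfying }\mathbf{(A)}}\ \#\big\{\text{non-zero weak solutions of \eqref{Eq}}\big\}=
\begin{cases}3&\text{if }\mu_0>0,\\ 1&\text{if }\mu_0\le0.\end{cases}
\end{equation}
The lower bound $3$ is Theorem \ref{ThmThree}; its proof adapts known methods. The upper bounds are our main result, Theorem \ref{ThmExact}. The nonlinearity there depends on $\xi$ and $a$. Theorem \ref{ThmDet} gives a single deterministic $f$ for which \eqref{Eq} has almost surely finitely many solutions. Theorem \ref{ThmDisc} gives a superlinear Dirichlet problem on a disc with exactly three non-zero solutions, which contradicts the statement of \cite[Theorem 1.1]{LL}. In all these examples $zf(x,z)$ is comparable to a power $|z|^\ell$ and $f(x,z)/z$ increases with $|z|$. The exponent $\ell$ is close to $2$ and $f$ depends on $x$. We do not settle the case of a prescribed exponent, such as cubic growth, nor the case of $x$-independent nonlinearities.

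The idea is to let $f(x,z)/z$ vary slowly with $\log|z|$. A solution of given amplitude then nearly solves a homogeneous equation $(-H+a)u=V_+u^+-V_-u^-$, and we need an increasing family of pairs $(V_+,V_-)$, tending to infinity everywhere, for which that equation has no non-zero solution. It is classical that testing against an eigenfunction can exclude solutions of such jumping problems \cite{AP,Dan}. We use pairs of supersolutions instead. They show that a tiny disc where $V_+$ is huge acts on $u^+$ like a hole with Dirichlet conditions, and many tiny holes dominate any given potential, as in \cite{RT}. In dimension two the holes of one sign can spread among those of the other sign without creating solutions, and this can be repeated at smaller and smaller scales.

\smallskip

Section \ref{SecBasics} reduces the Anderson operator to a weighted Laplacian, and Section \ref{SecThree} proves the existence of three solutions. The family $(V_+,V_-)$ is built in Section \ref{SecJump}. It is turned into nonlinearities in Section \ref{SecFinite}. Section \ref{SecDisc} deals with the disc.

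\medskip

\noindent\textbf{\textsf{Notation --}} {\it We write $dx$ for the Riemannian volume, $v^\pm=\max(\pm v,0)$, and $B(A,r)$, $\overline B(A,r)$ for the open and closed $r$-neighbourhoods of a point or set $A$. Differential inequalities are meant in the weak sense.}

\section{Basics on the Anderson operator}\label{SecBasics}

\subsection{The ground state transform}
We use two facts from Sections 3 and 4 of \cite{BDM}, where the opposite sign convention is used.
\begin{itemize}
\item[--] The operator $H$ is self-adjoint and bounded above, with discrete spectrum. For suitable constants $c_r$, the resolvents of $H_r=\Delta+e^{r\Delta}\xi-c_r$ converge in probability to that of $H$ as $r\to0$, as operators from $L^2(\mcS)$ into a H\"older space.
\item[--] The kernel of $e^{tH}$ satisfies two-sided Gaussian bounds for small $t$. In particular it is bounded below by a positive constant for each such $t$.
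\end{itemize}
Let $\scrE$ be the form domain of $-H$, and $\mu_0\le\mu_1\le\cdots$ the eigenvalues of $-H+a$. The following change of unknown is well known; see \cite{MO,Moe} for versions on the torus.

\begin{lem}\label{LemGround}
Almost surely, for every $a\in L^p(\mcS)$ with $p>1$, there is a continuous function $\phi>0$ such that $\scrE=\phi H^1(\mcS)$ and, with $dm=\phi^2dx$,
$$
\big\langle(-H+a)\phi v,\phi w\big\rangle=Q(v,w):=\int_\mcS(\nabla v\cdot\nabla w+\mu_0vw)\,dm .
$$
\end{lem}

\begin{proof}
By the two facts, the lowest eigenvalue $\lambda$ of $-H$ is simple, with a continuous positive eigenfunction $\phi_0$. Take a sequence $r\to0$ along which the resolvents converge almost surely. Then $-H_r$ has eigenpairs $(\lambda_r,\phi_r)$ converging to $(\lambda,\phi_0)$ in $\R\times L^2$. Applying the resolvent to $\phi_r$ shows that the convergence is uniform. So $\phi_r>0$ eventually, and
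$$
\phi_r^{-1}(-H_r)\phi_r=\lambda_r-\phi_r^{-2}\Div(\phi_r^2\nabla\,\cdot\,).
$$
The coefficients on the right converge uniformly, so the resolvents converge. This proves the case $a=0$.

For general $a$, the form $\int(|\nabla v|^2+(\lambda+a)v^2)\phi_0^2\,dx$ is closed and bounded below on $H^1$. Its ground state $\phi_1$ is continuous and positive by the De Giorgi--Nash--Moser theory, as $p>1$. Multiplication by $\phi_1$ is a bijection of $H^1\cap L^\infty$. For $v$ in that space, testing the equation of $\phi_1$ against $\phi_1v^2$ shows that the value of the form at $\phi_1v$ is $Q(v,v)$, with $\phi=\phi_0\phi_1$. We conclude by density and polarization.
\end{proof}

We work from now on on the event of Lemma \ref{LemGround}, and set
$$
L=-\phi^{-2}\Div(\phi^2\nabla\,\cdot\,)+\mu_0 .
$$
Apart from Theorem \ref{ThmDet}(ii), nothing else about the noise is used, so the other results also hold for $H=\Delta$.

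\subsection{Linear equations}
We record three standard facts. For the elliptic estimates see \cite[Chapter 8]{GT} and \cite[Chapter 4]{HL}.
\begin{itemize}
\item[\textbf{(F1)}] If $v\in H^1$ and $Lv=h\in L^2$, then $v$ is H\"older continuous and satisfies Kato's inequality $Lv^\pm\le\pm\one_{\{\pm v>0\}}h$. For bounded $U$ and $h$, the minimum of two $H^1$ solutions of $(L-U)\psi\ge h$ is again a solution of this inequality.
\item[\textbf{(F2)}] If $V$ is bounded and $v\in H^1\setminus\{0\}$ solves $Lv=Vv$, then $v\neq0$ almost everywhere. Indeed, the quotient of $v$ by a positive local solution solves a planar equation $\Div(A\nabla w)=0$. It is thus the real part of a quasiregular map \cite[Chapter 16]{AIM}, so it is constant or has almost everywhere non-zero gradient. One concludes by connectedness. (Compare \cite{Moe}.)
\item[\textbf{(F3)}] Let $\lambda_0(V)<\lambda_1(V)\le\cdots$ be the eigenvalues of $L-V$, for $V$ bounded, so that $\lambda_i(0)=\mu_i$. They are $1$-Lipschitz in $V\in L^\infty$, and $\lambda_i(V)>\lambda_i(V')$ if $V<V'$ almost everywhere. The ground state is continuous and positive.
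\end{itemize}

\section{Three weak solutions}\label{SecThree}

Let $f\in C^1(\mcS\times\R)$ and $F(x,z)=\int_0^zf(x,t)\,dt$. \textbf{\textsf{Assumption (A)}} of \cite{BER} asks for the following, uniformly in $x$.
\begin{itemize}
\item {\it For some $\ell>2$ one has $|f|\lesssim1+|z|^{\ell-1}$ and $|\partial_zf|\lesssim1+|z|^{\ell-2}$, and $f=o(z)$ as $z\to0$.}
\item {\it One has $F\ge0$, and there is $\gamma>2$ such that $0<\gamma F\le zf$ for large $|z|$.}
\end{itemize}
The strict inequality, which excludes $f=0$, is implicit in \cite{BER}. A \emph{weak solution} of \eqref{Eq} is a critical point of the $C^2$ functional
$$
\Phi(u)=\frac12\big\langle(-H+a)u,u\big\rangle-\int_\mcS F(x,u)\,dx
$$
on $\scrE$. Equivalently, $u=\phi v$ with $v\in H^1$ and $Lv=\phi^{-1}f(\cdot,\phi v)$. Weak solutions are continuous by (F1). The functional $\Phi$ satisfies the Palais--Smale condition \cite[Proposition 11]{BER}.

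The next proof follows the invariant sets method of Liu \& Sun \cite{LS}, with the neighbourhoods of cones of Bartsch, Liu \& Weth \cite{BLW}.

\begin{thm}\label{ThmThree}
If $\mu_0>0$ and $f$ satisfies \textup{\textbf{(A)}}, then \eqref{Eq} has a positive, a negative and a sign-changing weak solution.
\end{thm}

\begin{proof}
Choose $c>0$ such that $g=f+cz$ satisfies $zg\ge0$. We have $|g|\le(c+\mu_0/2)|z|+C|z|^{\ell-1}$. Give $\scrE$ the norm $\|u\|^2=\langle(-H+a+c)u,u\rangle$. By Lemma \ref{LemGround}, $u^+$ and $u^-$ belong to $\scrE$ and are orthogonal. The gradient of $\Phi$ is $u-\mathsf A(u)$, where $\mathsf A(u)=(-H+a+c)^{-1}g(\cdot,u)$ is locally Lipschitz.

Let $\scrP$ be the cone of non-negative functions. For $w=\mathsf A(u)$,
$$
\|w^-\|^2=-\int g(\cdot,u)w^-\,dx\le\int\Big((c+\mu_0/2)u^-+C(u^-)^{\ell-1}\Big)w^-\,dx .
$$
Since $\|u^-\|_{L^q}\le\|u-u'\|_{L^q}$ for all $u'\in\scrP$, this gives
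$$
\dist(w,\scrP)\le\|w^-\|\le\frac{c+\mu_0/2}{c+\mu_0}\dist(u,\scrP)+C\dist(u,\scrP)^{\ell-1}.
$$
The same bound holds with $\scrP$ replaced by $-\scrP$ or by $\{0\}$. So $\mathsf A$ preserves the convex sets $\{\dist(\cdot,\pm\scrP)\le r\}$ for all small $r\ge0$. They are therefore forward invariant under the flow $\dot u=-u+\mathsf A(u)$, and so are the open sets $\scrD^\pm=\{\dist(\cdot,\pm\scrP)<r\}$. Moreover $0$ is asymptotically stable. Let $\scrO$ be its open basin of attraction. On the invariant set $\scrD^+\cap\scrD^-$ all $L^q$ norms with $q<\infty$ are $O(r)$, hence $\|\mathsf A(u)\|=O(r)$. By Duhamel's formula $\scrD^+\cap\scrD^-\subset\scrO$ if $r$ is small.

The set $\partial\scrO$ is forward invariant and $\Phi\ge0$ on it. By the Palais--Smale condition, each trajectory in $\partial\scrO$ accumulates at a critical point in $\partial\scrO$, which is non-zero.

Take non-zero $u_1,u_2\in\scrP$ with disjoint supports. On the quadrant $\{t_1u_1-t_2u_2\,;\,t_i\ge0\}$ the function $\Phi$ tends to $-\infty$, so $\partial\scrO$ separates $0$ from infinity there. Hence $\partial\scrO$ contains a continuum that meets both half-axes. The trajectories issued from the half-axes give non-zero solutions in $\scrP$ and $-\scrP$, which do not vanish by Harnack's inequality. The points of the continuum whose trajectory enters $\scrD^+$, respectively $\scrD^-$, form two disjoint non-empty relatively open sets. Some point lies in neither. Its trajectory accumulates at a solution outside $\scrD^+\cup\scrD^-$, which changes sign.
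\end{proof}

\section{Jumping potentials without solutions}\label{SecJump}

A \emph{jumping potential} is a pair $V=(V_+,V_-)$ of bounded functions on $\mcS$. We write
$$
V[v]=V_+v^+-V_-v^- .
$$

\subsection{Barriers}

\begin{defn}
A \emph{barrier} for $V$ is a pair $\psi_\pm\in H^1\cap L^\infty$ such that, for a constant $\omega>0$,
$$
\psi_++\psi_-\ge0,\qquad (L-V_\pm)\psi_\pm\ge\omega .
$$
It is a \emph{$(K,d)$-barrier} if $\omega=d^{-2}$ and the quantities $d^2|V_\pm|$, $|\psi_\pm|$ and $\|\nabla\psi_\pm\|_{L^2(B(x,d))}$ are everywhere at most $K$.
\end{defn}

The functions $\psi_\pm$ may change sign. Increasing $V_\pm$ on the set where $\psi_\pm$ is negative preserves the differential inequality.

\begin{prop}\label{PropBarrier}
\textup{(i)} If $V$ has a barrier, then $0$ is the only solution in $H^1$ of $Lv=V[v]$.

\textup{(ii)} There is a constant $C_K$, depending only on $K$, with the following property for $d$ small enough in terms of $K,\mcS,\phi,\mu_0$. If $V$ has a $(K,d)$-barrier and $v\in H^1$ solves $Lv=V[v]+h$, then
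$$
\|\phi v\|_\infty\le C_K\,d^2\,\|\phi h\|_\infty .
$$
\end{prop}

\begin{proof}
Let $Lv=V[v]+h$ with $h$ bounded, and let $\chi\ge0$ be Lipschitz. Test Kato's inequality for $v^+$ against $\chi(\psi_++\psi_-)\ge0$, and subtract the equation tested against $\chi\psi_-$. We get
\begin{equation}\label{EqKato}
\sum_\pm\Big(Q(v^\pm,\chi\psi_\pm)-\int V_\pm v^\pm\chi\psi_\pm\,dm\Big)\le3\max_\pm\|\psi_\pm\|_\infty\int\chi|h|\,dm .
\end{equation}
Now test the inequality satisfied by $\psi_\pm$ against $\chi v^\pm$, and compare with \eqref{EqKato}:
\begin{equation}\label{EqWeighted}
\omega\int\chi|v|\,dm\le3\max_\pm\|\psi_\pm\|_\infty\int\chi|h|\,dm+\sum_\pm\int\nabla\chi\cdot\big(v^\pm\nabla\psi_\pm-\psi_\pm\nabla v^\pm\big)\,dm .
\end{equation}
Taking $\chi=1$ and $h=0$ gives (i).

For (ii) we may assume $|h|\le1/\phi$. Below, $C$ depends only on $K$. For small $d$, on balls of radius $3d$, the metric is nearly Euclidean and $\phi$ varies by a factor at most $2$. The local boundedness estimate \cite[Theorem 4.1]{HL} and Caccioppoli's inequality for the subsolutions $v^\pm$ give
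\begin{equation}\label{EqLocal}
\sup_{B(x,d)}|v|+\|\nabla v\|_{L^2(B(x,d))}\le C\Big(d^{-2}\int_{B(x,3d)}|v|+\frac{d^2}{\phi(x)}\Big).
\end{equation}
Fix $x_0$ and take $\chi=\exp(-\kappa\dist(\cdot,x_0)/d)$ with $0<\kappa\le1$, so that $|\nabla\chi|\le\kappa\chi/d$. Cover $\mcS$ by balls of radius $d$ whose triples have bounded overlap. By Cauchy--Schwarz and \eqref{EqLocal} on each ball, the last term of \eqref{EqWeighted} is at most
$$
C\kappa\Big(d^{-2}\int\chi|v|\,dm+\int\chi\phi\,dx\Big).
$$
Choose $\kappa$ with $C\kappa\le1/2$. Then \eqref{EqWeighted} yields $\int\chi|v|\,dm\le Cd^2\int\chi\phi\,dx$. As $\phi$ is uniformly continuous and positive, $\int\chi\phi\,dx\le Cd^2\phi(x_0)$ for small $d$, uniformly in $x_0$. Using \eqref{EqLocal} at $x_0$ we obtain $\phi(x_0)|v(x_0)|\le Cd^2$.
\end{proof}

\subsection{Barriers at one scale}
We fix the absolute constants
$$
R_0=e^{13},\qquad T=10^5R_0^2,\qquad\theta=e^{-T},\qquad\Lambda=4\theta^{-2}.
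$$
For $d$ below the injectivity radius, choose a maximal $3d$-separated set $X^+\subset\mcS$, and form $X^-$ by moving each of its points by a distance $d$. The points of $X^+\cup X^-$ are at mutual distance at least $d$, and $B(X^\pm,4d)=\mcS$. The \emph{enlargement} of a set $A\subset X^\pm$ is
$$
\widehat A=\big\{x\in X^\pm\,;\,\dist(x,A)\le9d\big\}.
$$
In the next lemma $A^\pm$ are the centres of the holes already present. Point (b) leaves room for new holes of one sign.

\begin{lem}\label{LemScale}
For each $\Theta\ge1$ there are positive constants $\sigma(\Theta),\delta(\Theta),C(\Theta)$ such that the following holds for $d$ small enough in terms of $\Theta,\mcS,\phi,\mu_0$. Let $A^\pm\subset X^\pm$, let $O\subset\mcS$ be open, and let $0\le U_\pm\le\delta(\Theta)d^{-2}$ and $\omega>0$. Let $\Psi_\pm\in H^1$ be continuous, with $1\le\Psi_\pm\le\Theta$ and
\begin{equation}\label{EqOuter}
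(L-U_\pm)\Psi_\pm\ge\omega\quad\text{in }O\setminus\overline B(A^\pm,2R_0d).
\end{equation}
Then there are continuous functions $\psi_\pm\in H^1$ such that
\begin{itemize}
\item[(a)] $-2T\le\psi_\pm\le3T\Theta$ and $\psi_++\psi_-\ge0$, and $\psi_\pm>0$ outside $B(A^\pm,R_0d/2)$;
\item[(b)] $\psi_+\le-1$ on $B(\widehat{A^+},3\theta d)$, and $\psi_-\le-1$ on $B(A^-,3\theta d)$;
\item[(c)] $(L-U_\pm)\psi_\pm\ge\min\big(\sigma(\Theta)d^{-2},\omega\big)-\Lambda d^{-2}\one_{B(A^\pm,\theta d)}$ in $O$;
\item[(d)] $\|\nabla\psi_\pm\|_{L^2(B(x,d))}\le C(\Theta)+3T\|\nabla\Psi_\pm\|_{L^2(B(x,d))}$ for all $x$.
\end{itemize}
The same statement holds with the two signs exchanged.
\end{lem}

\begin{proof}
\emph{Step 1: model functions.} For $z\in\mcS$ set $r_z=\dist(\cdot,z)/d$ and
$$
G_z=\log r_z\ \text{ if }r_z\ge\theta,\qquad G_z=-T-\frac12+\frac{r_z^2}{2\theta^2}\ \text{ if }r_z\le\theta .
$$
Within half the injectivity radius of $z$, the function $G_z$ is $C^{1,1}$ and
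$$
\Delta G_z=2\theta^{-2}d^{-2}\one_{\{r_z<\theta\}}+O(1),
$$
with an $O(1)$ that depends only on $\mcS$. For $x\in A^+$ and $y\in A^-$ define
$$
g_x=G_x-5-\frac{14}{T}\sum_{z\in X^-\cap B(x,R_0d)}G_z,\qquad g_y=2(G_y+T-2).
$$
For small $d$ the sum has at most $5R_0^2$ terms, so its coefficients add up to less than $1/100$. Each of its terms satisfies $G_z\le\log(r_x+R_0)$. This gives the lower bounds
\begin{equation}\label{EqLower}
\begin{gathered}
g_x\ge-T-7,\qquad g_x\ge0.99\log r_x-5.1\ge7\ \text{ if }r_x\ge R_0/2,\\
g_y\ge-5,\qquad g_y\ge2T-8\ \text{ if }r_y\ge1/4 .
\end{gathered}
\end{equation}
At a given point at most one $z\in X^-$ has $r_z<1/2$, and it contributes at most $15$ to $g_x$. No such $z$ exists at a point within $3\theta d$ of $X^+$. Hence
\begin{equation}\label{EqUpper}
\begin{gathered}
g_x\le3T-1\ \text{ if }r_x\le2R_0,\qquad g_x\le-2\ \text{ on }B(\widehat{\{x\}},3\theta d),\\
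g_y\le3T-1\ \text{ if }r_y\le2R_0,\qquad g_y\le-3/2\ \text{ on }B(y,3\theta d).
\end{gathered}
\end{equation}
We claim that
\begin{equation}\label{EqSum}
g_x+g_y\ge2 .
\end{equation}
If $r_y\ge1/4$ this follows from \eqref{EqLower}. It also does if $r_y<1/4$ and $y$ does not appear in the sum defining $g_x$, since then $r_x\ge R_0/2$. In the remaining case $3/4\le r_x\le R_0+1$, and with $t=-G_y\in[0,T+1/2]$ we have
$$
g_x+g_y\ge-7+\frac{14t}{T}+2(T-2-t).
$$
The right hand side is affine in $t$ and at least $2$ at both ends of the interval. This proves \eqref{EqSum}.

Finally, fix $R=R(\Theta)>2R_0$ so large that $g_x\ge3T\Theta+1$ where $r_x=R$, and $g_y\ge3T\Theta+1$ where $r_y=R$.

\smallskip
\emph{Step 2: correction.} Let now $x$ be any point of $A^+\cup A^-$, and $B_x=B(x,Rd)$. On $B_x$ we have
$$
-\Delta g_x\ge-\Lambda d^{-2}\one_{B(x,\theta d)}-O(1),\qquad |g_x|+d|\nabla g_x|+d^2|\Delta g_x|\le C(\Theta).
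$$
Let $\widetilde g_x$ solve
$$
-\phi^{-2}\Div(\phi^2\nabla\widetilde g_x)=-\Delta g_x+3\sigma d^{-2}\ \text{ in }B_x,\qquad\widetilde g_x=g_x\ \text{ on }\partial B_x .
$$
With $\rho=\phi^2/\phi(x)^2$, the difference $w=\widetilde g_x-g_x\in H^1_0(B_x)$ satisfies
$$
-\Div(\rho\nabla w)=\Div\big((\rho-1)\nabla g_x\big)-(\rho-1)\Delta g_x+3\sigma\rho\,d^{-2}.
$$
After rescaling, the global estimate \cite[Theorem 8.16]{GT} and the energy estimate give
$$
\|w\|_\infty+\|\nabla w\|_{L^2}\le C(\Theta)\big(\|\rho-1\|_{L^\infty(B_x)}+\sigma\big),
$$
and $w$ is continuous on $\overline{B_x}$. Choose $\sigma=\sigma(\Theta)$, then $d$, so small that this bound is at most $1/2$. If $\delta(\Theta)$ and $d$ are small enough, the terms $(\mu_0-U_\pm)\widetilde g_x$ and $O(1)$ cost at most $2\sigma d^{-2}$. So for $x\in A^\pm$,
\begin{equation}\label{EqPiece}
(L-U_\pm)\widetilde g_x\ge\sigma d^{-2}-\Lambda d^{-2}\one_{B(x,\theta d)}\quad\text{in }B_x .
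\end{equation}

\smallskip
\emph{Step 3: gluing.} Put $\widetilde g_x=+\infty$ outside $B_x$, and define
$$
\psi_\pm=\min\Big(3T\Psi_\pm,\ \min_{x\in A^\pm}\widetilde g_x\Big).
$$
Near $\partial B_x$ we have $\widetilde g_x>3T\Theta$, so $\widetilde g_x$ can be dropped from the minimum there. Near any point of $\overline B(A^\pm,2R_0d)$ some $\widetilde g_x$ is below $3T$, by \eqref{EqUpper}, so $3T\Psi_\pm$ can be dropped there. Thus $\psi_\pm$ is continuous and in $H^1$. Locally in $O$ it is a minimum of finitely many functions that satisfy the inequality in (c), by \eqref{EqOuter} and \eqref{EqPiece}. So (c) follows from (F1). Since $|\widetilde g_x-g_x|\le1/2$, point (a) follows from \eqref{EqLower} and \eqref{EqSum}, and (b) from \eqref{EqUpper}. Point (d) holds because the number of balls $B_x$ that meet a ball of radius $d$ is bounded in terms of $R$.
\end{proof}

Suppose $O=\mcS$. By (b) and (c), the pair $\psi_\pm$ is a barrier for $V_\pm=U_\pm+P_\pm$, with constant $\min(\sigma(\Theta)d^{-2},\omega)$, whenever the $P_\pm$ are bounded and
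\begin{equation}\label{EqP}
P_\pm\ge\Lambda d^{-2}\one_{B(A^\pm,\theta d)},\qquad P_+=0\text{ off }B(\widehat{A^+},3\theta d),\qquad P_-=0\text{ off }B(A^-,3\theta d).
\end{equation}

\subsection{From one scale to the next}\label{SubsecPath}
Fix an absolute integer $N$ such that
\begin{equation}\label{EqN}
N\ge5/\theta,\qquad2\Lambda N^{-2}\le\delta(6T),\qquad48T\Lambda N^{-2}\le\sigma(1).
\end{equation}
Set $d_n=N^{-n}$ and $s_n=\log d_n^{-2}$. For large $n$, let $X_n^\pm$ be the sets above at scale $d_n$. For $A\subset X_n^\pm$ put
$$
P_n(A)=\Lambda d_n^{-2}\sum_{x\in A}b_{n,x},
$$
where $b_{n,x}$ is smooth and $\one_{B(x,\theta d_n)}\le b_{n,x}\le\one_{B(x,2\theta d_n)}$.

Our initial data are an integer $n_0$, smooth functions $0\le U^0_\pm\le\frac12\Lambda d_{n_0-1}^{-2}$, and non-empty sets $S_{n_0}^\pm\subset X_{n_0}^\pm$. For $n>n_0$ define the \emph{seeds}
$$
S_n^\pm=X_n^\pm\cap B\big(X_{n-1}^\pm,\,2\theta d_{n-1}+4d_n\big).
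$$
They fill the holes of the previous scale and stay close to them:
\begin{equation}\label{EqSeeds}
B(X_{n-1}^\pm,2\theta d_{n-1})\subset B(S_n^\pm,4d_n),\qquad B(S_n^\pm,2\theta d_n)\subset B(X_{n-1}^\pm,3\theta d_{n-1}).
\end{equation}
For $n\ge n_0$ let $U_{n,\pm}=U^0_\pm+\sum_{n_0\le i<n}P_i(X_i^\pm)$.

We define a path $V(s)$ of jumping potentials for $s\ge s_{n_0}$. At time $s_n$ it equals $U_{n,\pm}+P_n(A^\pm)$ with $A^\pm=S_n^\pm$. During $[s_n,s_{n+1}]$ we make the following moves.
\begin{enumerate}
\item Replace $A^+$ by its enlargement, and repeat until $A^+=X_n^+$.
\item Do the same with $A^-$.
\item Add $P_{n+1}(S_{n+1}^\pm)$ to $V_\pm$.
\end{enumerate}
Each move gets the same share of the time interval. During a move, $V$ goes from its old value to its new one by convex interpolation, with a fixed smooth non-decreasing profile that is constant near both ends.

A point of $X_n^\pm$ within $kd_n$ of $A^\pm$ is reached after $k$ enlargements. To see this, sample a geodesic at spacing at most $d_n$ and replace each sample by a point of $X_n^\pm$ within $4d_n$ of it. So the number of moves is finite. For $n>n_0$ it is at most $10N+1$, because $B(S_n^\pm,5Nd_n)=\mcS$. The path is therefore smooth in $(x,s)$, and $0\le V_\pm,\partial_sV_\pm\le Ce^s$ for some constant $C$. We call it the \emph{refinement path}. Its construction involves $\mcS$ and the initial data, but not $\phi$ or $\mu_0$.

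\begin{prop}\label{PropPath}
There are an absolute constant $K$ and an integer $n_1=n_1(\mcS,\phi,\mu_0)$ such that $V(s)$ has a $(K,d_n)$-barrier whenever $s\in[s_n,s_{n+1}]$, $n>n_0$ and $n\ge n_1$.
\end{prop}

\begin{proof}
First apply Lemma \ref{LemScale} at scale $d_{n-1}$, with $O=\mcS$, $A^\pm=X_{n-1}^\pm$, $U_\pm=0$ and $\Psi_\pm=1$. Condition \eqref{EqOuter} is void. Add $2T+1$ to the resulting functions. We get functions, now called $\Psi_\pm$, with $1\le\Psi_\pm\le6T$, whose gradients are bounded in $L^2$ on balls of radius $d_{n-1}$ by an absolute constant, and such that
$$
L\Psi_\pm\ge\sigma(1)d_{n-1}^{-2}-3T|\mu_0|\quad\text{outside }\overline B(X_{n-1}^\pm,\theta d_{n-1}).
$$
We have $U_{n,\pm}\le2\Lambda d_{n-1}^{-2}$ everywhere, and $U_{n,\pm}\le2\Lambda d_{n-2}^{-2}$ outside $B(X_{n-1}^\pm,2\theta d_{n-1})$. By \eqref{EqN} and the first inclusion in \eqref{EqSeeds}, for large $n$,
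$$
U_{n,\pm}\le\delta(6T)d_n^{-2},\qquad(L-U_{n,\pm})\Psi_\pm\ge\tfrac12\sigma(1)d_{n-1}^{-2}\ \text{ outside }\overline B(S_n^\pm,4d_n).
$$
So Lemma \ref{LemScale} applies at scale $d_n$, with $\Theta=6T$ and $U_\pm=U_{n,\pm}$, for all sets $A^\pm\supset S_n^\pm$. Take for $A^\pm$ the sets at the start of the current move. Then $P_\pm=V_\pm(s)-U_{n,\pm}$ satisfies \eqref{EqP}, with the signs exchanged for moves of type (2). For the move of type (3) this is the second inclusion in \eqref{EqSeeds}, at rank $n+1$.

We obtain a barrier with constant $cd_n^{-2}$, where $c=\min\big(\sigma(6T),\sigma(1)/(2N^2)\big)$. Divide it by $c$. The required bounds follow from (a), (d) and $V_\pm(s)\le2\Lambda N^2d_n^{-2}$.
\end{proof}

\section{Equations with finitely many solutions}\label{SecFinite}

\subsection{The nonlinearity associated with a path}
Call a smooth path $(V(s))_{s\in\R}$ \emph{admissible} if it is a refinement path for $s\ge s_{n_0}$, if $V_\pm=e^sW_0$ near $s=-\infty$ for a smooth function $W_0$, and if, for a constant $C_V$,
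$$
0\le V_\pm\le C_Ve^s,\qquad0\le\partial_sV_\pm\le C_Ve^s .
$$
For $0<\eps\le1$ set $f_\eps(x,0)=0$ and
$$
f_\eps(x,z)=\Big(V_{\sgn z}\big(x,\eps\log|z|\big)+\eps|z|^\eps\Big)z .
$$

\begin{lem}\label{LemA}
The function $f=f_\eps$ satisfies \textup{\textbf{(A)}} with $\ell=2+\eps$ and $\gamma=2+\eps^2/(C_V+1)$. Moreover, for some positive constants $c,C$,
\begin{equation}\label{EqStrong}
c|z|^\ell\le zf(x,z)\le C|z|^\ell,\qquad\frac{|f(x,z)|}{|z|^{\gamma-1}}\ \text{ is non-decreasing in $|z|$ on each half-line}.
\end{equation}
\end{lem}

\begin{proof}
The function $f$ is smooth for $z\ne0$ and equals $(W_0+\eps)|z|^\eps z$ near $z=0$, so it is $C^1$. The growth bounds follow from those on $V$. The quotient $q=f/z$ satisfies
$$
z\partial_zq=\eps\,\partial_sV_{\sgn z}+\eps^2|z|^\eps\ge(\gamma-2)q .
$$
This is the monotonicity in \eqref{EqStrong}. Integrating it gives $\gamma F\le zf$.
\end{proof}

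Let $u\ne0$ be a weak solution of \eqref{Eq} with $f=f_\eps$. Define its \emph{level} $s$ and its \emph{profile} $v$ by
$$
s=\eps\log\|u\|_\infty,\qquad\phi v=u/\|u\|_\infty .
$$
For $0<t\le1$ we have $t\,|V_\pm(s+\eps\log t)-V_\pm(s)|\le C_Ve^s\eps\,t|\log t|\le C_V\eps e^s$. Hence
\begin{equation}\label{EqProfile}
Lv=V(s)[v]+h,\qquad\|\phi v\|_\infty=1,\qquad\|\phi h\|_\infty\le(C_V+1)\,\eps\,e^s .
\end{equation}
From now on we take $n_1$ so large that Proposition \ref{PropBarrier}(ii) applies to $d=d_n$ for all $n\ge n_1$.

\begin{prop}\label{PropLevels}
There is $\eps_0>0$, depending only on $C_V$, and a real number $\underline s$ independent of $\eps$, such that for $\eps\le\eps_0$ all non-zero weak solutions have their level in $[\underline s,s_{\max(n_1,n_0+1)}]$.
\end{prop}

\begin{proof}
If $s\in[s_n,s_{n+1}]$ with $n\ge\max(n_1,n_0+1)$, Propositions \ref{PropBarrier} and \ref{PropPath} applied to \eqref{EqProfile} give $1\le C_K(C_V+1)N^2\eps$. This is false for small $\eps$.

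For the lower bound, note that $Lv=qv$, where $q=f(\cdot,u)/u$ satisfies $0<q\le(C_V+1)e^s$ almost everywhere, by (F2). If $(C_V+1)e^s$ is below the least positive $\mu_i$, then (F3) shows that no $\lambda_i(q)$ vanishes. This is a contradiction.
\end{proof}

\subsection{A deterministic nonlinearity}

\begin{thm}\label{ThmDet}
There is $\ell_0>2$, depending only on $\mcS$, such that for each $\ell\in(2,\ell_0]$ there is a deterministic function $f$ satisfying \textup{\textbf{(A)}} and \eqref{EqStrong} with the following properties.
\begin{itemize}
\item[(i)] Almost surely, for all $p>1$ and $a\in L^p(\mcS)$, the set of weak solutions of \eqref{Eq} is bounded in $L^\infty$ and compact in $\scrE$.
\item[(ii)] For each deterministic $a\in L^p(\mcS)$ with $p>1$, this set is almost surely finite.
\end{itemize}
\end{thm}

\begin{proof}
Fix $n_0$ in terms of $\mcS$, and take $U^0_\pm=0$ and $S^\pm_{n_0}=X^\pm_{n_0}$. Extend the refinement path to an admissible path that vanishes for $s\le s_{n_0}-1$. This path is deterministic, and so is $\eps_0$. Take $f=f_\eps$ with $\eps=\ell-2\le\eps_0$. By Proposition \ref{PropLevels}, the uniform norms of the non-zero solutions are bounded above and below. By the equation and (F1), these solutions form a compact subset of $\scrE$. This proves (i).

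For (ii) it suffices to show that almost surely all non-zero solutions are non-degenerate, hence isolated. We use the usual transversality argument. Write $\xi=\sum\gamma_ih_i$, where $(h_i)$ is an orthonormal basis of eigenfunctions of $\Delta$ and the $\gamma_i$ are independent standard Gaussians. The Hessian $\Phi''(u)$ is a symmetric Fredholm operator. Call a solution $u$ \emph{$k$-regular} if no non-zero element of $\ker\Phi''(u)$ is orthogonal in $L^2$ to all the $h_iu$ with $i\le k$. A non-zero solution is $k$-regular for some $k$, since it is almost everywhere non-zero and the kernel has finite dimension.

Fix $k$. The operator $H'=H-\sum_{i\le k}\gamma_ih_i$ is the limit in probability of the operators $\Delta+e^{r\Delta}(\xi-\sum_{i\le k}\gamma_ih_i)-c_r$, so it is independent of $(\gamma_i)_{i\le k}$. Given $H'$, consider the pairs $(t,u)\in\R^k\times\scrE$ such that $u$ is a $k$-regular solution of \eqref{Eq} for the operator $H'+\sum_{i\le k}t_ih_i$. By the implicit function theorem they form a separable $C^1$ manifold of dimension $k$. The degenerate solutions are the critical points of the map $(t,u)\mapsto t$ on it. By Sard's theorem the critical values are Lebesgue negligible. The event that a degenerate $k$-regular solution exists is the projection of a Borel set, so it is measurable for the completed probability. By Fubini's theorem it is negligible. We conclude by taking the union over $k$.
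\end{proof}

\subsection{The exact count}
Together with Theorem \ref{ThmThree} and \cite[Theorem 12]{BER}, the next statement proves \eqref{EqMain}.

\begin{thm}\label{ThmExact}
Almost surely, for every $a\in L^p(\mcS)$ with $p>1$, and every $\ell>2$ close enough to $2$, there is a function $f$ satisfying \textup{\textbf{(A)}} and \eqref{EqStrong} such that \eqref{Eq} has exactly three non-zero weak solutions if $\mu_0>0$, and exactly one if $\mu_0\le0$.
\end{thm}

\begin{proof}
We build an admissible path along which the equation $Lv=V(s)[v]$ has exactly three rays of solutions in the first case, and one in the second. We then show that each ray accounts for at most one solution of \eqref{Eq}.

\smallskip
\emph{Step 1: a simple eigenvalue.} Let $j$ be the least index $j\ge1$ with $\mu_j>0$. Then $\mu_{j-1}<\mu_j$. Let $b\ge0$ be a smooth approximation of a Dirac mass at a point where some eigenfunction for $\mu_j$ does not vanish. On the eigenspace of $\mu_j$, the form $\int be^2\,dm$ is close to a rank one form, so its largest eigenvalue is simple. By first order perturbation theory, $\lambda_j(tb)$ is simple and positive for small $t>0$. The smooth positive function $W=tb+\lambda_j(tb)$ then satisfies
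$$
\lambda_{j-1}(W)<0=\lambda_j(W)<\lambda_{j+1}(W).
$$
Let $\eta$ span the kernel of $L-W$. It changes sign since $j\ge1$, and it is almost everywhere non-zero. Choose smooth functions $\beta_\pm\ge0$ that are positive exactly on $\{\pm\eta>0\}$. Take them so small that $W_0=W-\beta_+-\beta_-$ is positive and $\lambda_{j-1}(W_0)<0$. Set
$$
U^0_\pm=W_0+2\beta_\pm .
$$

\smallskip
\emph{Step 2: the functions $\Psi_\pm$ for the first scale.} Let $Z_k^\pm=\{\pm\eta\ge1/k\}$. We claim that
\begin{equation}\label{EqClosed}
\lambda_0\big(U^0_\pm-k\one_{Z_k^\pm}\big)>0\quad\text{for large }k .
\end{equation}
Suppose this fails for the sign $+$, say. Along a subsequence the $L^2$-normalized ground states $w_k>0$ are bounded in $H^1$, with $k\int_{Z_k^+}w_k^2\,dm$ bounded, and they satisfy $Lw_k\le U^0_+w_k$. A weak limit $w\ge0$ is non-zero, vanishes almost everywhere on $\{\eta>0\}$, and satisfies $Lw\le W_0w$. Since $Q(w,\eta^+)=0$, we get
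$$
\int Ww\eta^-\,dm=-Q(w,\eta)=Q(w,\eta^-)\le\int W_0w\eta^-\,dm .
$$
So $w$ also vanishes almost everywhere on $\{\eta<0\}$, a contradiction.

Fix $k$ such that \eqref{EqClosed} holds and the sets $Z^\pm=Z_k^\pm$ are non-empty. Let $\Psi_\pm$ be the corresponding ground states, normalized by $\min\Psi_\pm=1$. For some $\omega>0$ we have $(L-U^0_\pm)\Psi_\pm\ge\omega$ outside $Z^\pm$. Let $\Theta$ bound $\Psi_\pm$, and set
$$
S_{n_0}^\pm=X_{n_0}^\pm\cap B(Z^\pm,4d_{n_0}),
$$
so that $Z^\pm\subset B(S_{n_0}^\pm,4d_{n_0})$. We take $n_0\ge n_1$ so large that three things hold: the bound on $U^0_\pm$ required in Section \ref{SubsecPath} is met; Lemma \ref{LemScale} applies at scale $d_{n_0}$ to $\Theta$, $U^0_\pm$ and $\Psi_\pm$; and $P_{n_0}(S_{n_0}^\pm)$ is supported in $\{\pm\eta>0\}$.

\smallskip
\emph{Step 3: the path.} For $s\ge s_{n_0}$ we take the refinement path with these data. For $s\le s_{n_0}$ we set
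$$
V_\pm(s)=\alpha_1(s)W_0+\alpha_2(s)\beta_\pm+\alpha_3(s)P_{n_0}(S_{n_0}^\pm),
$$
with smooth non-decreasing functions $\alpha_i$ such that
\begin{itemize}
\item[--] $\alpha_1=e^s$ near $-\infty$, $\alpha_1'>0$ on $(-\infty,0)$, and $\alpha_1=1$ on $[0,\infty)$;
\item[--] $\alpha_2=0$ on $(-\infty,0]$, $\alpha_2'>0$ on $(0,2)$, $\alpha_2(1)=1$, and $\alpha_2=2$ on $[2,\infty)$;
\item[--] $\alpha_3=0$ on $(-\infty,2]$, and $\alpha_3=1$ on $[3,\infty)$.
\end{itemize}
This path is admissible. We list the non-zero solutions of $Lv=V(s)[v]$ for $s\le s_{n_0+1}$.

For $s\le0$ the equation is linear, with potential $\alpha_1W_0$, and $\lambda_j(\alpha_1W_0)>0$ by (F3). If $\mu_0\le0$, then $\lambda_{j-1}(\alpha_1W_0)<\mu_{j-1}\le0$, and there is no solution. If $\mu_0>0$, then $j=1$, and $\lambda_0(\alpha_1(s)W_0)$ vanishes at exactly one $s<0$. This gives two rays, spanned by the ground state and by its opposite.

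For $0\le s<1$ a solution satisfies $Lv=qv$ with $W_0\le q<W$ almost everywhere. Then $\lambda_{j-1}(q)<0<\lambda_j(q)$, so there is none.

For $1\le s\le s_{n_0}$, testing against $\eta$ gives $\int(V(s)[v]-Wv)\eta\,dm=0$. Where $v\eta<0$ the integrand is $(\beta_++\beta_-)|v\eta|>0$. Where $v\eta>0$ it is at least $(\alpha_2-1)(\beta_++\beta_-)v\eta$. So there is no solution for $s>1$. For $s=1$ we get $v\eta\ge0$, hence $Lv=Wv$, and the solutions are the positive multiples of $\eta$.

For $s_{n_0}\le s\le s_{n_0+1}$, Lemma \ref{LemScale} and \eqref{EqP} give a barrier, as in the proof of Proposition \ref{PropPath}, with the functions $\Psi_\pm$ of Step 2. So there is no solution.

We have found three pairs $(s_*,\eta_*)$ with $\|\phi\eta_*\|_\infty=1$ if $\mu_0>0$, and one otherwise. For each of them put $q_*=V_{\sgn\eta_*}(s_*)$ and $\dot q_*=\partial_sV_{\sgn\eta_*}(s_*)$. Then
\begin{equation}\label{EqTransversal}
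\eta_*\ne0\ \text{a.e.},\qquad\ker(L-q_*)=\R\eta_*,\qquad\int\dot q_*\eta_*^2\,dm>0 .
\end{equation}

\smallskip
\emph{Step 4: counting.} Consider non-zero solutions of \eqref{Eq} for $f=f_\eps$, along a sequence $\eps\to0$. By Proposition \ref{PropLevels} their levels lie in $[\underline s,s_{n_0+1}]$. By \eqref{EqProfile} and (F1), a subsequence of the pairs (level, profile) converges in $\R\times C^0(\mcS)$ to one of the pairs $(s_*,\eta_*)$. It remains to exclude that two sequences of solutions $u_\eps\ne u'_\eps$ have the same limit pair.

Suppose they do. Write $u_\eps=e^{t_\eps/\eps}\phi w_\eps$, where $t_\eps$ is fixed by $\int w_\eps\eta_*\,dm=\int\eta_*^2\,dm$, and define $(t'_\eps,w'_\eps)$ in the same way. Both pairs converge to $(s_*,\eta_*)$ in $\R\times C^0(\mcS)$. They solve $Lw=\Gamma_\eps(\cdot,t,w)$, with
$$
\Gamma_\eps(x,t,w)=\Big(V_{\sgn w}\big(x,t+\eps\log|\phi w|\big)+\eps e^t|\phi w|^\eps\Big)w .
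$$
This function is $C^1$ in $(t,w)$. Its derivatives $\partial_w\Gamma_\eps$ and $\partial_t\Gamma_\eps$ are bounded on bounded sets, uniformly in $\eps$. They converge locally uniformly on $\{w\ne0\}$ to $V_{\sgn w}(x,t)$ and $\partial_sV_{\sgn w}(x,t)\,w$ respectively.

Divide $(t_\eps-t'_\eps,w_\eps-w'_\eps)$ by its norm in $\R\times L^2$. By the equation, the quotient is bounded in $\R\times H^1$. So a subsequence converges in $\R\times L^2$ to a non-zero pair $(\tau,\zeta)$, with $\int\zeta\eta_*\,dm=0$. As $\eta_*\ne0$ almost everywhere, dominated convergence gives
$$
(L-q_*)\zeta=\tau\,\dot q_*\eta_* .
$$
Testing against $\eta_*$ and using \eqref{EqTransversal} gives $\tau=0$. Then $\zeta\in\R\eta_*$, so $\zeta=0$, a contradiction.

For small $\eps$ there are thus at most three non-zero solutions if $\mu_0>0$, and at most one otherwise. Theorem \ref{ThmThree} and \cite[Theorem 12]{BER} give the reverse inequalities.
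\end{proof}

\section{A Dirichlet problem with exactly three solutions}\label{SecDisc}

We finish with the classical setting of \cite{AR,Wang}. Let $D$ be the unit disc of $\R^2$.

\begin{thm}\label{ThmDisc}
For every $\ell>2$ close enough to $2$ there is $f\in C^1(\overline D\times\R)$, satisfying \textup{\textbf{(A)}} and \eqref{EqStrong}, such that $-\Delta u=f(\cdot,u)$ has exactly three non-zero solutions in $H^1_0(D)$.
\end{thm}

\begin{proof}
View $\overline D$ as a subset of a large flat torus $\mcS$. In Section \ref{SecJump} take $L=-\Delta$ on $\mcS$, that is $\phi=1$ and $\mu_0=0$. In (F3) and Sections \ref{SecThree} and \ref{SecFinite}, the numbers $\mu_i>0$ and $\lambda_i(V)$ now stand for Dirichlet eigenvalues, and solutions are taken in $H^1_0(D)$. The proof of Theorem \ref{ThmThree} applies unchanged. The boundary affects the proof of Theorem \ref{ThmExact} in three places.

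\smallskip
\emph{The refinement path.} In Section \ref{SubsecPath} replace $X_n^\pm$ by the set $Y_n^\pm$ of its points that lie in $D$ at distance at least $R_0d_n$ from $\partial D$, and take enlargements inside $Y_n^\pm$. For $n>n_0$ we have $X_n^\pm\cap B(Y_{n-1}^\pm,3\theta d_{n-1})\subset Y_n^\pm$, so \eqref{EqSeeds} still holds.

Let $D_n$ be the concentric disc of radius $1-(R_0+4)d_n$. Each point of $D_n$ is within $4d_n$ of $Y_n^\pm$, and each point of $Y_n^\pm$ is within $4d_n$ of $\overline{D_n}$. It follows that $\overline D\subset\overline B(Y_n^\pm,(R_0+8)d_n)$. Sampling segments in $D_n$ shows that enlargements exhaust $Y_n^\pm$, in at most an absolute number of moves when $n>n_0$.

Use Lemma \ref{LemScale} with $O=D$. Its condition \eqref{EqOuter} is still void for $A^\pm=Y_{n-1}^\pm$. So the proof of Proposition \ref{PropPath} gives barriers whose differential inequalities hold in $D$. By point (a) of Lemma \ref{LemScale}, they are positive outside a compact subset of $D$.

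\smallskip
\emph{The barrier estimates.} Proposition \ref{PropBarrier} holds for such barriers and for $v\in H^1_0(D)$ solving the equation in $D$. Indeed, the extensions of $v^\pm$ by zero satisfy $-\Delta v^\pm\le V_\pm v^\pm+|h|$ on all of $\mcS$, which gives \eqref{EqLocal}. Take $\vartheta\in C_c^\infty(D)$ with $0\le\vartheta\le1$, equal to $1$ wherever $\psi_+$ or $\psi_-$ is negative. Inequality \eqref{EqKato} for the weight $\vartheta\chi$ is proved as before. For the weight $(1-\vartheta)\chi$ it follows by testing the inequalities for $v^\pm$ against $(1-\vartheta)\chi\psi_\pm\ge0$. Adding the two gives \eqref{EqKato}. Since $\chi v^\pm\in H^1_0(D)$, inequality \eqref{EqWeighted} follows, and the rest of the proof is the same.

\smallskip
\emph{The first scale.} In Step 1 the functions $W$ and $\beta_\pm$ can be taken smooth on $\mcS$, with $\eta$ extended by zero. In Step 2 the sets $Z^\pm$ are compact in $D$, so $S_{n_0}^\pm\subset Y_{n_0}^\pm$ for large $n_0$. The ground states now vanish on $\partial D$. We replace them by the solutions of
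$$
\big(-\Delta-U^0_\pm+k\one_{Z^\pm}\big)\Psi_\pm=1\ \text{ in }D,\qquad\Psi_\pm=1\ \text{ outside }D .
$$
They are continuous, and positive by \eqref{EqClosed} and the maximum principle. After normalization they satisfy \eqref{EqOuter} with $O=D$.

\smallskip
Proposition \ref{PropLevels} and Steps 3 and 4 now apply as written, with $j=1$.
\end{proof}

\end{document}
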